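\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\PC}{PC}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Id}{Id}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
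\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Critically periodic endomorphisms of projective space and Dunkl systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an endomorphism of $\CP^n$, $n\ge2$, all of whose critical components are periodic. Examples descend from Thurston's pullback maps, by work of Koch. We classify the post-critical loci of such maps, assuming that their branches are smooth and transverse in codimension two and that $f$ is not a skew product. They are exactly the irreducible hyperplane arrangements that carry a Dunkl system, in the sense of Couwenberg, Heckman and Looijenga. The map $f$ is the developing map of a flat logarithmic connection. It is determined by its local degrees and its action on the hyperplanes, and is defined over a CM field. On the braid arrangement, Koch's maps are the only examples.
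\end{abstract}
\maketitle

\section{Introduction}\label{sec:Intro}

Let $f:\CP^n\to\CP^n$ be a holomorphic map of algebraic degree $d>1$. It is induced by a homogeneous polynomial self-map $F$ of $V=\C^{n+1}$ with $F^{-1}(0)=0$. Its \emph{critical locus} $\Crit(f)$ is the hypersurface $\det DF=0$, and its \emph{post-critical locus} is
$$\PC(f):=\bigcup_{k>0}f^k(\Crit(f)).$$
If $\PC(f)$ is algebraic, then $f$ is \emph{post-critically finite (PCF)}. We say that $f$ is \emph{critically periodic} if every irreducible component of $\Crit(f)$ is periodic, and \emph{critically fixed} if every such component is mapped to itself.

When $n=1$, PCF maps are plentiful. DeMarco, Koch and McMullen \cite{DKM20} showed that every finite set of two or more algebraic points is a post-critical set. When $n\ge2$ they are sparse \cite{IRS19,GTV23}, and the richest known supply comes from Teichm\"uller theory. Let $\phi$ be a topological polynomial with periodic critical points and $n+3$ marked points. Koch \cite{Koc13} showed that an inverse of Thurston's pullback map descends to a meromorphic self-map $R_\phi$ of $\cM_{0,n+3}$, and that $R_\phi$ extends to a critically periodic endomorphism of $\CP^n$. Here $\cM_{0,n+3}$ is the complement of the \emph{braid arrangement}
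$$\cB=\bigcup_{i<j}\{x_i=x_j\}\quad\text{in}\quad V=\C^{n+2}/\C(1,\dots,1).$$
Ramadas \cite{Ram19} placed these endomorphisms at the bottom of a hierarchy. If the fully ramified point of $\phi$ has period $\ell$ instead of being fixed, then $R_\phi$ is algebraically stable on a Hassett space $X_\ell$, and $X_1=\CP^n$.

Two questions arise. Which hypersurfaces can take the place of $\cB$? And on $\cB$ itself, does Thurston's pullback account for all the examples? In this paper we answer the second question, and we answer the first under the following local hypothesis.

\begin{Def}
A reduced hypersurface in $\CP^n$ is \emph{ordinary} if, outside a subvariety of codimension at least three in $\CP^n$, its local analytic branches are smooth and pairwise transverse.
\end{Def}

Thus a plane curve is ordinary if its singularities are ordinary multiple points, of any multiplicity. The definition places no restriction on degrees. Nevertheless, we show:

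\begin{thm}\label{thm:Linear}
Let $f$ be an endomorphism of $\CP^n$, where $n\ge2$.
\begin{enumerate}
\item If $\Crit(f)$ and $f(\Crit(f))$ are ordinary, then both are unions of hyperplanes, and $M=DF$ satisfies
\begin{equation}\label{eq:ODE}
dM=M\sum_H m_HP_H\frac{dh}{h}.
\end{equation}
Here $H=\{h=0\}$ runs over the critical hyperplanes, $m_H$ is the multiplicity of $H$ in $\det M$, and $P_H$ is a constant projection with kernel $H$.
\item If $f$ is PCF and $\Crit(f)\cup\PC(f)$ is ordinary, then this hypersurface is a union of hyperplanes.
\end{enumerate}
\end{thm}

Equation (\ref{eq:ODE}) says that $F$ is the developing map of a flat logarithmic connection. Such connections were studied by Couwenberg, Heckman and Looijenga \cite{CHL05}. A \emph{Dunkl system} on a hyperplane arrangement $\cA$ in $V$ consists of weights $a_H$, which for us are always positive, and a Hermitian inner product on $V$, such that $d+\sum_{H\in\cA}a_HP_H\,dh/h$ is flat when $P_H$ is the orthogonal projection onto $H^\perp$. We call $\cA$ a \emph{Dunkl arrangement} if it carries a Dunkl system.

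We say that $f$ is a \emph{skew product} if some iterate of $F$ descends to a self-map of $V/X$, for a linear subspace $0\ne X\ne V$. This means that an iterate of $f$ permutes the fibers of a linear projection, or has a totally invariant hyperplane. Every critically periodic map of $\CP^1$ gives rise to skew products in all dimensions, by adding coordinates $x_i^d$. We therefore set skew products aside. Our main result is:

\begin{thm}\label{thm:Main}
Let $D\subset\CP^n$ be an ordinary hypersurface, where $n\ge2$. The following are equivalent.
\begin{enumerate}
\item $D$ is the post-critical locus of a critically periodic endomorphism that is not a skew product.\label{it:periodic}
\item $D$ is the critical locus of a critically fixed endomorphism that is not a skew product.\label{it:fixed}
\item $D$ is an irreducible Dunkl arrangement.\label{it:Dunkl}
\item $D$ is a hyperplane arrangement whose Riemann--Hurwitz equations have a stable solution.\label{it:RH}
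\end{enumerate}
\end{thm}

An arrangement is irreducible if it is not a product. Condition (\ref{it:RH}) is a finite system of linear equations and inequalities, written out in Section \ref{sec:Flats}, that depends only on the intersection lattice. Its equivalence with (\ref{it:Dunkl}) is essentially due to de Borbon and Panov \cite{dBP26}. The equivalence with the two dynamical conditions is our contribution. Informally:

\medskip
\noindent\textit{In dimension two or more, a critically periodic map without tangencies is a skew product or a hypergeometric period map with trivial monodromy.}
\medskip

We also describe the maps themselves.

\begin{thm}\label{thm:Rigid}
Let $n\ge2$, and let $f$ be a critically periodic endomorphism of $\CP^n$ that is not a skew product, with $\PC(f)$ ordinary. Then $f$ is determined by the arrangement $\PC(f)$, the multiplicities $m_H$, and the permutation that it induces on the hyperplanes. It is conjugate to a map defined over a totally real or CM number field.
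\end{thm}

In dimension one the last statement fails already for the polynomials $z^2+c$ whose critical point has period three. Finally, we obtain a converse to Koch's theorem.

\begin{thm}\label{thm:Koch}
Let $n\ge2$, and let $f$ be an endomorphism of $\CP^n$ with $\Crit(f)\subseteq\cB$ and $f(\cB)\subseteq\cB$. Then there are integers $\mu_1,\dots,\mu_{n+2}\ge0$ and a permutation $\sigma$ such that, up to a scalar,
$$F(x)_{\sigma(i)}=\int^{x_i}\prod_j(z-x_j)^{\mu_j}\,dz .$$
That is, $f=R_\phi$ for a topological polynomial $\phi$ whose critical points are marked and whose marked points are periodic.
\end{thm}

\subsection{Earlier work on PCF endomorphisms}
The subject begins with Forn\ae ss and Sibony \cite{FS92}. Besides Koch's maps, the critically periodic examples include Crass's maps with symmetric group symmetry \cite{Cra05} and some of Ingram's minimally critical maps \cite{Ing20}. Their post-critical loci are hyperplane arrangements, hence ordinary. Astorg \cite{Ast20} studied the dynamics of PCF endomorphisms under a transversality hypothesis of a similar flavor to ours. There has since been much progress on their dynamics, including periodic cycles, Fatou sets and hyperbolicity of the post-critical complement \cite{DLTW26,Le26,SZ26a,SZ26b}. These works start from a given PCF map, and Sun and Zhao \cite{SZ26a} point out how few are known. Our concern is which ones exist.

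\subsection{Dunkl arrangements}
Dunkl systems were introduced in \cite{CHL05} to generalize the ball quotient structures that Deligne and Mostow \cite{DM86} found on $\cM_{0,n+3}$. They are closely tied to the equality case of the Miyaoka--Yau inequality, and to polyhedral K\"ahler metrics \cite{dBP24,dBP25}. The mirrors of any finite complex reflection group form a Dunkl arrangement \cite{CHL05}. So Theorem \ref{thm:Main} attaches critically fixed endomorphisms to every irreducible reflection group of rank at least three. For well-generated groups, polynomial solutions of equations like (\ref{eq:ODE}) appear in the theory of multiarrangements, where they are built from invariant theory \cite{Yos02,HMRS19}. Our construction does not use a group.

\subsection{The proofs}
For Theorem \ref{thm:Linear}, we first determine the local forms of $F$ in codimension two. They show that $\ker DF$ splits the normal sequence of each critical component. As in Van de Ven's theorem \cite{VdV59}, this makes the component linear. We then compute the degree of a degeneracy locus of $DF$ in two ways. The answers differ by a sum of degrees of Gauss maps of the branch components, so these components are linear too.

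To construct an endomorphism from a Dunkl system, we multiply the weights by a parameter $t$. Hirzebruch's inequality for line arrangements \cite{Hir83} implies that the connection is rigid; this is where we need $n\ge2$. Rigidity forces the monodromy to be periodic in $t$. As in the work of Etingof and Varchenko on periodic pencils \cite{EV24}, periodicity yields a shift operator. We show that its value at $t=0$ is the Jacobian matrix of a critically fixed endomorphism.

\subsection{Organization}
Section \ref{sec:Dunkl} concerns arrangements and Dunkl systems. In Section \ref{sec:Ordinary} we study endomorphisms with ordinary ramification and prove Theorem \ref{thm:Linear}. Section \ref{sec:Monodromy} contains the construction. Theorems \ref{thm:Main}, \ref{thm:Rigid} and \ref{thm:Koch} are proved in Section \ref{sec:Proof}.

\subsection{Conventions}
The ground field is $\C$. We put $r=n+1=\dim V$ and $c=d-1$. Except in Lemma \ref{lem:ODE}, we assume $r\ge3$. Subvarieties of $\CP^n$ are identified with their cones in $V$, and an arrangement is identified with the union of its hyperplanes. The letter $h$ always denotes a linear form with kernel $H$.

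\section{Hyperplane arrangements and Dunkl systems}\label{sec:Dunkl}

\subsection{Weights and residues}\label{sec:Flats}
Let $\cA$ be a finite nonempty set of linear hyperplanes in $V$. A \emph{flat} is an intersection of members of $\cA$. For a subspace $X$, set $\cA_X=\{H\in\cA\mid H\supseteq X\}$. The arrangement is \emph{reducible} if $V=X\oplus Y$ with $X,Y\ne0$ and $\cA=\cA_X\cup\cA_Y$. If $\cA$ is irreducible, then the forms $h$ span $V^*$, and a linear map that preserves every $H\in\cA$ is a scalar.

Given numbers $a_H$ or operators $A_H$ indexed by $\cA$, we write $a_X$ and $A_X$ for their sums over $\cA_X$, and we put $\abs a=\sum_Ha_H$. Positive weights $a_H$ are \emph{stable} if
\begin{equation}\label{eq:stable}
a_X<\frac{\codim X}{r}\,\abs a\qquad\text{for every subspace }0\ne X\ne V.
\end{equation}
It suffices to check this for flats. An arrangement that has stable weights is irreducible.

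Let $L\subset H$ be a flat of codimension two. Put $\epsilon_{L,H}(a)=a_{H'}$ if $\cA_L=\{H,H'\}$, and $\epsilon_{L,H}(a)=a_L/2$ if $\abs{\cA_L}\ge3$. The \emph{Riemann--Hurwitz equations} of $\cA$ are
\begin{equation}\label{eq:RH}
\sum_{L\subset H}\epsilon_{L,H}(a)=\frac{r-1}{r}\,\abs a\qquad(H\in\cA),
\end{equation}
where the sum is over flats of codimension two. For the multiplicities of an endomorphism, they will express the Riemann--Hurwitz formula for $f|_H$.

\begin{Def}
A \emph{residue system} on $\cA$ is a family of operators $A_H\in\End(V)$ with $A_H|_H=0$, such that for every flat $L$ of codimension two, $A_L$ preserves every hyperplane in $\cA_L$. Its \emph{weights} are the numbers $a_H=\tr A_H$.
\end{Def}

\begin{lem}\label{lem:residues}
Let $(A_H)$ be a residue system with weights $a$, and let $A=\sum_HA_H$.
\begin{enumerate}
\item Let $L$ be a flat of codimension two. If $\abs{\cA_L}\ge3$, then $A_L$ acts on $V/L$ as the scalar $a_L/2$. If $\cA_L=\{H,H'\}$, then the image of $A_{H'}$ lies in $H$.
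\item If $\cA$ is irreducible, then $A$ is a scalar. If $A$ is a scalar, then $a$ satisfies (\ref{eq:RH}).
\end{enumerate}
\end{lem}
\begin{proof}
An operator on a plane with three invariant lines is a scalar. If $\cA_L=\{H,H'\}$, then $A_L(H)$ is the image of $A_{H'}$. This proves (1), and shows that $\tr(A_L|_H)=\epsilon_{L,H}(a)$. Since $A_H|_H=0$, we have $A|_H=\sum_{L\subset H}A_L|_H$. So $A$ preserves every $H$, and $\tr(A|_H)$ is the left side of (\ref{eq:RH}). This proves (2).
\end{proof}

The quadratic form $e_2(T)=\frac12((\tr T)^2-\tr T^2)$ vanishes on operators of rank at most one. So, for any family with $A_H|_H=0$, the number $e_2(\sum A_H)$ is a sum over pairs of distinct hyperplanes. Grouping the pairs by their intersection gives
\begin{equation}\label{eq:e2}
e_2\Big(\sum_HA_H\Big)=\sum_{\codim L=2}\det(A_L\text{ on }V/L).
\end{equation}

\subsection{Dunkl systems}
For $B_H\in\End(V)$, the connection $d+\sum B_H\,dh/h$ is flat if and only if
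\begin{equation}\label{eq:flat}
[B_H,B_L]=0\qquad\text{for every flat $L$ of codimension two and every }H\in\cA_L;
\end{equation}
see \cite{Koh83,CHL05}. A self-adjoint operator commutes with the orthogonal projection $P_H$ exactly when it preserves $H$. Hence weights and an inner product form a Dunkl system exactly when $(a_HP_H)$ is a residue system. The next statement and its proof are a version of the criterion of \cite{dBP26}.

\begin{prop}\label{prop:criterion}
For positive weights $a$ on $\cA$, the following are equivalent:
\begin{enumerate}
\item $\cA$ is irreducible and carries a Dunkl system with weights $a$;
\item $a$ is stable and satisfies (\ref{eq:RH}).
\end{enumerate}
\end{prop}
\begin{proof}
Assume (1). By Lemma \ref{lem:residues}, $\sum a_HP_H=(\abs a/r)\Id$ and (\ref{eq:RH}) holds. Let $0\ne X\ne V$, and let $\Pi$ be the orthogonal projection onto $X^\perp$. Then
$$\frac{\codim X}{r}\,\abs a=a_X+\sum_{H\not\supseteq X}a_H\tr(\Pi P_H).$$
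The terms of the last sum are non-negative, and vanish only when $H\supseteq X^\perp$. By irreducibility one of them is positive. So $a$ is stable.

Assume (2). By the Kempf--Ness theorem, stability gives an inner product with $\sum a_HP_H=(\abs a/r)\Id$; see \cite[Section 2]{dBP26}. Put $q_L=a_Ha_{H'}$ if $\cA_L=\{H,H'\}$, and $q_L=a_L^2/4$ if $\abs{\cA_L}\ge3$. With $A_H=a_HP_H$, we have $\det(A_L\text{ on }V/L)\le q_L$. Equality means that the two normal lines are orthogonal in the first case, and that $A_L$ is a scalar on $L^\perp$ in the second. Multiplying (\ref{eq:RH}) by $a_H$ and summing gives
$$\sum_Lq_L=\frac{r-1}{2r}\abs a^2=e_2\Big(\sum_HA_H\Big).$$
By (\ref{eq:e2}), equality holds for every $L$. So $(A_H)$ is a residue system.
\end{proof}

Equations (\ref{eq:RH}) have rational coefficients, and stability is an open condition. Thus every irreducible Dunkl arrangement carries a Dunkl system with integer weights.

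\subsection{Uniqueness of residues}
We use Hirzebruch's inequality \cite{Hir83} in the following form. Consider $s$ lines in $\CP^2$, no $s-1$ of which are concurrent, and let $t_j$ be the number of points that lie on exactly $j$ of them. Then $t_2+t_3\ge s$.

\begin{lem}\label{lem:unique}
On an irreducible arrangement, a residue system is determined by its weights.
\end{lem}
\begin{proof}
The difference of two such systems is a residue system with zero weights. Write it as $(w_H\otimes h)$, with $w_H\in H$. By Lemma \ref{lem:residues}, for every flat $L$ of codimension two,
\begin{equation}\label{eq:nilpotent}
\sum_{H\supset L}w_H\otimes h=0\quad\text{in }\End(V/L).
\end{equation}
The term of $H$ is nonzero exactly when $w_H\notin L$, and it is then nilpotent with kernel $H/L$. Up to three nonzero nilpotent operators on a plane, with distinct kernels, are linearly independent. So (\ref{eq:nilpotent}) has either no nonzero terms or at least four.

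First let $r=3$, so that $\cA$ consists of lines in $\CP^2$. Irreducibility means that every point is missed by at least two lines of $\cA$. Suppose that $S=\{H\mid w_H\ne0\}$ has $s>0$ elements. For $H\in S$ let $p_H=[w_H]\in H$. By the previous paragraph:
\begin{itemize}
\item[($*$)] A multiple point of $\cA$ that lies on $H\in S$, and on at most three lines of $S$, equals $p_H$.
\end{itemize}
Hence the arrangement $S$ satisfies $2t_2+3t_3\le s$. If the lines of $S$ are not concurrent, then either Hirzebruch's inequality applies, or exactly $s-1\ge2$ of them are concurrent and $t_2\ge s-1$. Both cases are impossible. So the lines of $S$ pass through a common point $o$. Choose two lines of $\cA$ that miss $o$. By ($*$), both pass through $p_H$ for every $H\in S$. So all the $p_H$ are one point different from $o$, and $S$ consists of a single line $H$. By ($*$) again, every line of $\cA$ passes through $p_H$. This contradicts irreducibility.

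Now let $r$ be arbitrary, and suppose that (\ref{eq:nilpotent}) has a nonzero term for some $L$. Then there are $H_1,H_2\in\cA_L$ such that $w_{H_1}$ and $w_{H_2}$ span a complement $Y$ of $L$. Let $H'\notin\cA_L$, and put $X=L\cap H'$. The vectors $w_H$ modulo $X$ satisfy (\ref{eq:nilpotent}) for the arrangement $\cA_X$ in $V/X$, and are not all zero. By the case $r=3$, all but at most one of the lines of $\cA_X$ are concurrent. As $\abs{\cA_L}\ge4$, this gives $\cA_X=\cA_L\cup\{H'\}$. So $H_i\cap H'$ lies on only two hyperplanes, and (\ref{eq:nilpotent}) gives $w_{H_i}\in H'$. Thus every hyperplane of $\cA$ contains $L$ or $Y$, a contradiction.

Therefore each $w_H$ lies in every hyperplane of $\cA$, and so is zero.
\end{proof}

\subsection{Deformations and Galois conjugates}
Fix a Dunkl system with integer weights $a$ on an irreducible arrangement $\cA$, and put $A_H=a_HP_H$. If $X$ is invariant under all $A_H$, then each normal line lies in $X$ or in $X^\perp$, so $X$ is $0$ or $V$. That is, the tuple $(A_H)$ is irreducible.

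Recall from \cite{Pro76} that the conjugation invariants of tuples of matrices are generated over $\Q$ by the traces of finitely many words. The conjugacy class of an irreducible tuple is closed, and is determined by these traces.

Let $\cY$ be the variety of tuples $(B_H)_{H\in\cA}$ of rank one operators that satisfy (\ref{eq:flat}) and have $\tr B_H=a_H$. We do not require that $\ker B_H=H$.

\begin{lem}\label{lem:isolated}
\begin{enumerate}
\item Every point of $\cY$ near $(A_H)$ is conjugate to $(A_H)$.
\item In a suitable basis, all the $A_H$ are defined over a totally real or CM number field.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\cY^\circ\subseteq\cY$ be defined by three conditions: the hyperplanes $\ker B_H$ are distinct; three of them are dependent exactly when the corresponding members of $\cA$ are; and the weights $a$ are stable for them. This set is constructible and invariant under $\Aut(\C)$.

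It contains a neighborhood of $(A_H)$ in $\cY$. Indeed, distinctness, independence and stability are open conditions, so we need only check that dependent triples stay dependent. Let $\abs{\cA_L}\ge3$. By (\ref{eq:flat}), the linear forms defining $\ker B_H$ for $H\in\cA_L$ are eigenvectors of the transpose of $B_L$, with eigenvalues near $a_L/2$. Since $a_L/2$ has multiplicity two as an eigenvalue of $A_L$, these forms lie in a plane.

Let $(B_H)\in\cY^\circ$. Its kernels have the same Riemann--Hurwitz equations as $\cA$. By Proposition \ref{prop:criterion} they carry a Dunkl system with weights $a$. By (\ref{eq:flat}), $(B_H)$ is a residue system on them, so by Lemma \ref{lem:unique} it is this Dunkl system. Thus $(B_H)$ is irreducible, and the $B_H/a_H$ are orthogonal projections for some inner product. The trace of any fixed word is therefore bounded on $\cY^\circ$. A bounded constructible subset of $\C$ is finite. So $\cY^\circ$ is a finite union of closed conjugacy classes, which proves (1).

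The finite set of values of each trace is invariant under $\Aut(\C)$. Hence the traces of words in the $A_H$ generate a number field $K$. At every point of $\cY^\circ$, reversing a word conjugates its trace. So complex conjugation preserves $K$ and commutes with all embeddings of $K$ in $\C$. This means that $K$ is totally real or CM.

Write one of the operators as $A_{H_0}=v\otimes h_0$, and let $V_K$ be the $K$-span of the vectors $Wv$, where $W$ runs over words in the $A_H$. By irreducibility, $V_K$ spans $V$ and the forms $h_0W'$ span $V^*$. Since $h_0W'Wv=\tr(A_{H_0}W'W)\in K$, the space $V_K$ is a $K$-form of $V$. It is preserved by every $A_H$. This proves (2).
\end{proof}

\section{Endomorphisms with ordinary ramification}\label{sec:Ordinary}

In this section $F:V\to V$ is homogeneous of degree $d$ with $F^{-1}(0)=0$, and $M=DF$. Let $C$ be a critical component, of multiplicity $m_C$ in $\det M$. Near a general point of $C$, the map has the form $(x_1^{m_C+1},x_2,\dots,x_r)$ in suitable local coordinates. So $\ker M$ is a line complementary to the tangent space $TC$. We denote by $P_C$ the projection onto this line with kernel $TC$. It is a rational map from $C$ to $\End(V)$, invariant under scaling.

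\subsection{The logarithmic connection}
The following computation is in the spirit of \cite[Section 5]{CHL05}.

\begin{lem}\label{lem:ODE}
Let $r\ge2$. Suppose that every critical component is a hyperplane $H$, that $F(H)$ is a hyperplane, and that $P_H$ is constant. Then (\ref{eq:ODE}) holds, and $\sum m_HP_H=c\Id$. The hypotheses are automatic when $r=2$.
\end{lem}
\begin{proof}
Choose linear coordinates on the target so that the first vanishes on $F(H)$. Near a general point of $H$, the first component of $F$ is $h^{m_H+1}$ times a unit. So $M=\operatorname{diag}(h^{m_H},1,\dots,1)N$ with $N$ holomorphic and invertible, and
$$M^{-1}dM=m_HN^{-1}E_{11}N\frac{dh}{h}+N^{-1}dN.$$
On $H$, the first row of $N$ is a multiple of $h$, and the common kernel of the other rows is $\ker M$. Hence $N^{-1}E_{11}N=P_H$ on $H$. So $M^{-1}dM-\sum m_HP_H\,dh/h$ has no poles. Its coefficients are homogeneous of degree $-1$, so it vanishes. Contracting (\ref{eq:ODE}) with the Euler vector field gives $cM=M\sum m_HP_H$. The last statement follows from homogeneity.
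\end{proof}

\subsection{Local forms in codimension two}
Until the end of Section \ref{sec:Linearity}, we fix a hypersurface $D\supseteq\Crit(f)$ such that $D$ and $f(D)$ are both ordinary.

\begin{lem}\label{lem:local}
Let $Z\subset D$ be an irreducible cone of codimension two in $V$, and let $p\in Z$ be general. There are local coordinates $(x,y,z)$ at $p$ and $(u,v,z)$ at $F(p)$, with $z\in\C^{r-2}$, in which $Z=\{x=y=0\}$ and $F(x,y,z)=(g_z(x,y),z)$, as follows.
\begin{enumerate}
\item[(a)] If $D$ has at most two branches at $p$, then $D\subseteq\{xy=0\}$ and $g_z=(x^\alpha,y^\beta)$.
\item[(b)] If $D$ has at least three branches at $p$, then $g_z=G_z+(\text{terms of higher order})$, where $G_z:\C^2\to\C^2$ is homogeneous of some degree $\delta\ge1$ and $G_z^{-1}(0)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $p$ is general, $F$ maps the smooth germ $Z$ isomorphically to the smooth germ $F(Z)$. Also, the branches of $D$ at $p$ contain $Z$, and those of $F(D)$ at $F(p)$ contain $F(Z)$. Let $D'$ be the union of the images of the branches of $D$ at $p$. It contains the critical values of the germ of $F$ at $p$.

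Recall that a normal finite germ that is unramified outside $\{uv=0\}$ is toric. It corresponds to a subgroup of finite index in $\Z^2$, and is smooth only when this subgroup is $\alpha\Z\times\beta\Z$. So if $D'$ has at most two branches, then $F$ has the form in (a), and $D\subseteq F^{-1}(D')$ has at most two branches. It remains to obtain the form in (b) when three branches of $D$ have distinct images.

Choose $(u,v,z)$ with $F(Z)=\{u=v=0\}$, pull back $z$, and complete it to coordinates by equations $x,y$ of $Z$. Let $\delta$ be the order of $(u,v)\circ F$ along $Z$. Fix $z=z(p)$ and omit it from the notation. Since $p$ is general, the part $G$ of $g$ of degree $\delta$ is nonzero.

Let $E'$ be the exceptional curve of the blow-up of the target plane. We claim that only one divisor over the origin of the source plane dominates $E'$. Let $\Sigma$ be the normalized graph of the map from the source plane to this blow-up. It is finite over the blow-up, and is branched only along a normal crossings divisor. By the toric description, the preimage of $E'$ in $\Sigma$ is locally irreducible. It is also connected, being the fiber over the origin of the proper bimeromorphic map from $\Sigma$ to the source plane. So it is irreducible, as claimed.

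Let $E$ be the exceptional curve of the blow-up of the source plane. Each zero of $G$ on $E$ is a point of indeterminacy of $[u:v]$, so some divisor above it dominates $E'$. If the two components of $G$ are linearly independent, then $E$ itself dominates $E'$. By the claim, $G$ then has no zero on $E$, and we are done. Otherwise $G$ takes values in a line, and has at most one zero on $E$. Two of our three branches avoid this zero, so their images are both tangent to that line. This is impossible, since $F(D)$ is ordinary.
\end{proof}

\subsection{Linearity}\label{sec:Linearity}

\begin{prop}\label{prop:linear}
With $D$ as above:
\begin{enumerate}
\item Every critical component is a hyperplane $H$, the projection $P_H$ is constant, and (\ref{eq:ODE}) holds.
\item Every hyperplane contained in $D$ is mapped onto a hyperplane.
\item Suppose that $D$ is an arrangement. Put $A_H=m_HP_H$ if $H$ is critical, and $m_H=0$, $A_H=0$ otherwise. Then $(A_H)$ is a residue system and $m$ satisfies (\ref{eq:RH}). Moreover, $m_L$ is even for every flat $L$ of codimension two that lies on at least three hyperplanes.
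\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: the critical components.} Let $C$ be a critical component. We show that $P_C$ extends continuously to each branch of $C$ at a point $p$ as in Lemma \ref{lem:local}. In case (a), on the branch $x=0$, the kernel of $M$ is spanned by $\partial_x$, so this is clear; the branch $y=0$ is similar. In case (b), parametrize the branch by $(s\tau_z+O(s^2),z)$. Along it, $\ker M=\ker Dg_z$ and
$$Dg_z=s^{\delta-1}\big(DG_z(\tau_z)+O(s)\big).$$
We have $DG_z(\tau_z)\tau_z=\delta G_z(\tau_z)\ne0$. So $DG_z(\tau_z)$ has rank one, and $\ker M$ converges to its kernel, which is transverse to the branch.

Thus $P_C$ is regular in codimension one on the normalization of the projective variety $C$, and is therefore constant. In particular $TC$ is constant, so the cone $C$ is a hyperplane. Put $A_H=m_HP_H$ for each critical hyperplane $H$, and $A=\sum A_H$. Then $\tr A=\deg\det M=rc$.

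\emph{Step 2: the local residues.} Let $L\subset D$ be a linear subspace of codimension two, and apply Lemma \ref{lem:local} to $Z=L$. The operator $A_L$ kills $L$, and by Step 1 its image lies in the plane spanned by $\partial_x$ and $\partial_y$ at $p$. In case (a), it acts on this plane as $\operatorname{diag}(\alpha-1,\beta-1)$. In case (b), $\det DG_z$ is the initial form of $\det Dg_z$. So the critical lines of $G_z$ are cut out by the critical hyperplanes through $L$, with the same multiplicities and, by Step 1, the same projections. By Lemma \ref{lem:ODE} for $G_z$, the operator $A_L$ acts on the plane as the scalar $\delta-1$. In both cases, $A_L$ preserves every hyperplane $H$ with $L\subset H\subseteq D$.

\emph{Step 3: the Gauss maps.} Let $H\subseteq D$ be a hyperplane, critical or not. The top exterior power of the derivative of $F|_H$ is a $V^*$-valued form on $H$ of degree $(r-1)c$. Divide it by the greatest common divisor of its components. This gives a form $\nu_H$, of some degree $\gamma_H\ge0$, which is conormal to $F(H)$. If $\gamma_H=0$, then $F(H)$ is a hyperplane.

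We read off the common divisor from Lemma \ref{lem:local}. Its order along $Z\subset H$ is $\beta-1$ in case (a), if $H=\{x=0\}$, and is $\delta-1$ in case (b). If this order is positive, then $Z$ lies on a critical hyperplane other than $H$; in case (b) this is because $G_z$ has at least two critical lines. So $Z$ is a linear subspace $L$. For every linear $L\subset H$ of codimension two, the order equals $\tr(A_L|_H)$, by Step 2. Since $A|_H=\sum_{L\subset H}A_L|_H$, the operator $A$ preserves $H$, and $\gamma_H=(r-1)c-\tr(A|_H)$. Equivalently,
\begin{equation}\label{eq:eigen}
h\circ A=(c+\gamma_H)\,h .
\end{equation}
Summing over the critical hyperplanes, we obtain
\begin{equation}\label{eq:first}
\sum_Hm_H\gamma_H=\sum_Hm_H\tr(P_HA)-rc^2=\tr A^2-rc^2 .
\end{equation}

\emph{Step 4: a degeneracy locus.} Let $w\in V$ be general, and let $\Gamma$ be the zero scheme of $\adj(M)w$. Equivalently, $\Gamma$ is defined by the maximal minors of $M:V\to V/\C w$. It is supported on the critical hyperplanes. On a critical hyperplane $H$, the matrix $M$ kills a complement of $H$. So by Step 3, $\Gamma\cap H$ is supported on $\{\nu_H(w)=0\}$ and on the intersections of $H$ with other critical hyperplanes. Thus $\Gamma$ has the expected codimension two. It is defined by an $(r-1)\times r$ matrix of forms of degree $c$, so its degree is $\binom r2c^2$ \cite[Chapter 14]{Ful98}.

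We compute its multiplicities in the coordinates of Lemma \ref{lem:local}. There $w$ is a vector field with components $(w_u,w_v,w_z)$.

Let $Z$ be a component of $\{\nu_H(w)=0\}\subset H$. Since $w$ is general and the components of $\nu_H$ have no common factor, $Z$ is not contained in the singular locus of $D$. So $g_z=(x^{m_H+1},y)$, and the ideal of $\Gamma$ is $(x^{m_H},w_u)$. On $H$, the function $w_u$ is a unit times $\nu_H(w)$. These components therefore contribute $m_H\gamma_H$ to the degree.

Let $L$ be the intersection of two critical hyperplanes. Near $p\in L$, the ideal of $\Gamma$ is generated by the two entries of $\adj(Dg_z)\tilde w$, where $\tilde w=(w_u,w_v)-(\partial_zg_z)w_z$. The value $\tilde w(p)$ is a general vector. In case (a), the ideal is $(x^{\alpha-1},y^{\beta-1})$. In case (b), the initial forms of the generators are the entries of $\adj(DG_z)\tilde w(p)$. These have a common zero only if $\tilde w(p)$ lies on the image of a critical line of $G_z$, so they are coprime. The multiplicity along $L$ is therefore $(\alpha-1)(\beta-1)$ or $(\delta-1)^2$. By Step 2, it equals $\det(A_L\text{ on }V/L)$.

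Using (\ref{eq:e2}), we conclude that
$$\binom r2c^2=\sum_Hm_H\gamma_H+\frac12\big(r^2c^2-\tr A^2\big).$$
That is, $\sum m_H\gamma_H=\frac12(\tr A^2-rc^2)$. Comparison with (\ref{eq:first}) gives $\sum m_H\gamma_H=0$. So every critical hyperplane is mapped onto a hyperplane.

\emph{Step 5: conclusion.} Lemma \ref{lem:ODE} now gives (1), together with $A=c\Id$. By (\ref{eq:eigen}), $\gamma_H=0$ for every hyperplane $H\subseteq D$, which is (2). Statement (3) follows from Step 2 and Lemma \ref{lem:residues}, since $m_L=2(\delta-1)$ in case (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Linear}]
For (1), apply Proposition \ref{prop:linear} to $D=\Crit(f)$. For (2), apply it to $D=\Crit(f)\cup\PC(f)$, which contains $f(D)$. The critical components are hyperplanes, and by induction so are all their forward images.
\end{proof}

\subsection{A bound on multiplicities}

\begin{lem}\label{lem:bound}
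Suppose that the critical components of $F$ are hyperplanes and are mapped onto hyperplanes. Let $X$ be a subspace of codimension $k>0$ such that $F(X)$ is a subspace. Then $m_X\le kc$. If equality holds, then $F$ descends to a map $V/X\to V/F(X)$.
\end{lem}
\begin{proof}
Let $y_1,\dots,y_k$ be a basis of the linear forms that vanish on $F(X)$. The form $\Theta=F^*(dy_1\wedge\dots\wedge dy_k)$ is nonzero and has coefficients of degree $kc$. If $H\supseteq X$ is critical, we may take $y_1$ to be an equation of $F(H)$. So $h^{m_H}$ divides $\Theta$. This proves the inequality.

If equality holds, then $\Theta$ is a polynomial times a constant form. So the functions $y_i\circ F$ are invariant under translation by a subspace $X'$ of codimension $k$, namely the kernel of that form. They vanish on $X+X'$, and their common zero set has codimension $k$ because $F$ is finite. Hence $X'=X$.
\end{proof}

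\section{Endomorphisms from Dunkl systems}\label{sec:Monodromy}

In this section we fix a Dunkl system with integer weights $a$ on an irreducible arrangement $\cA$. The $P_H$ are its orthogonal projections. Let $U$ be the complement of $\cA$ in $V$. Fix $x_0\in U$ and put $\pi=\pi_1(U,x_0)$. In a general affine line through $x_0$, choose a simple loop $\ell_H$ around each $H$.

\subsection{Monodromy}
Let $B=(B_H)$ satisfy (\ref{eq:flat}), and let $Y$ be the multivalued solution of $dY=Y\sum B_H\,dh/h$ with $Y(x_0)=\Id$. Continuation along $\ell\in\pi$ replaces $Y$ by $\rho_B(\ell)Y$. If $B$ is small, then $\rho_B(\ell_H)$ is conjugate to $\exp(2\pi iB_H)$. The next lemma is the classical solution of the Riemann--Hilbert problem near the trivial representation; see \cite{Hai86}. We recall a proof.

\begin{lem}\label{lem:Hilbert}
The map $B\mapsto\rho_B$ is a homeomorphism from a neighborhood of $0$ in the variety (\ref{eq:flat}) to a neighborhood of the trivial representation in $\Hom(\pi,\GL(V))$.
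\end{lem}
\begin{proof}
The monodromy on our line is defined for all tuples $B$, and along $\ell_H$ it equals $\Id+2\pi iB_H+O(\|B\|^2)$. So the map is injective near $0$, by the inverse function theorem.

Let $\overline U$ be a smooth compactification of $U$ with normal crossings boundary. For $\rho$ near the trivial representation, form Deligne's extension of the associated flat bundle, using principal logarithms of the local monodromies. This gives an analytic family of bundles with logarithmic connection, specializing to the trivial one. Since $\overline U$ is rational, $H^1(\overline U,\mathcal O)=0$, so the family of bundles is trivial nearby. Normalize the trivialization at $x_0$. The logarithmic $1$-forms on $\overline U$ are spanned by the $dh/h$. Thus $\rho=\rho_B$ for a tuple $B$ that depends continuously on $\rho$ and vanishes when $\rho$ is trivial.
\end{proof}

For $t\in\C$, let $\rho_t$ be the representation attached to the tuple $(ta_HP_H)$. It is an entire function of $t$.

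\begin{lem}\label{lem:periodic}
There is an integer $N>0$ such that $\rho_{t+N}$ is isomorphic to $\rho_t$ for all small $t\ne0$.
\end{lem}
\begin{proof}
Let $\cR\subset\C^*\times\Hom(\pi,\GL(V))$ be the Zariski closure of the curve $t\mapsto(e^{2\pi it},\rho_t)$. It is irreducible. Its points $(q,\rho)$ satisfy
$$\rank(\rho(\ell_H)-\Id)\le1,\qquad\det\rho(\ell_H)=q^{a_H},$$
because these algebraic conditions hold on the curve for small $t$, hence for all $t$.

Fix a small $t_0\ne0$, and let $(q,\rho)\in\cR$ be near $(e^{2\pi it_0},\rho_{t_0})$. Write $q=e^{2\pi it}$ with $t$ near $t_0$. By Lemma \ref{lem:Hilbert}, $\rho=\rho_{tB}$ with $B$ near $(a_HP_H)$. By the two conditions above, $B\in\cY$. So by Lemma \ref{lem:isolated}, $\rho$ is conjugate to $\rho_t$.

Let $\ell\in\pi$ and put $\chi(t)=\tr\rho_t(\ell)$. We have shown that the regular map $(q,\tr\rho(\ell)):\cR\to\C^2$ sends a nonempty Euclidean open set into an analytic curve. It is therefore not dominant, and $Q(e^{2\pi it},\chi(t))=0$ for some nonzero polynomial $Q$. The entire functions $\chi(t+k)$, for $k\in\Z$, are all roots of the same nonzero polynomial over the field of meromorphic functions. So two of them coincide, and $\chi$ has a positive integer period.

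Finitely many traces determine the character of a representation of $\pi$. Let $N$ be a common period for them. Then $\rho_{t+N}$ and $\rho_t$ have the same character for all $t$. As $t\to0$, the operators $(\rho_t(\ell_H)-\Id)/2\pi it$ tend to the irreducible tuple $(a_HP_H)$. So $\rho_t$ is irreducible for small $t\ne0$, and is then determined by its character.
\end{proof}

\subsection{The shift operator at zero}

\begin{prop}\label{prop:exist}
Let $N$ be as in Lemma \ref{lem:periodic}, and put $m_H=Na_H$. There is an endomorphism $f$ of $\CP^n$ with critical divisor $\sum m_HH$ that maps each $H\in\cA$ to itself. It is not a skew product.
\end{prop}
\begin{proof}
Replace $a$ by $m$, so that the period is $1$. Put $\omega=\sum m_HP_H\,dh/h$ and $c=\abs m/r$. By Lemma \ref{lem:residues}, $\sum m_HP_H=c\Id$. Let $Y_t$ be the solution of $dY_t=tY_t\omega$ with $Y_t(x_0)=\Id$.

The linear equations $\rho_t(\ell)C=C\rho_{t+1}(\ell)$, for $\ell$ in a finite generating set of $\pi$, have coefficients holomorphic in $t$. They have a nonzero solution for every small $t\ne0$, hence also over the field of meromorphic germs at $t=0$. Multiplying by a power of $t$, we get a holomorphic solution $C_t$ with $C_0\ne0$. The matrix
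$$S_t=Y_t^{-1}C_tY_{t+1}$$
is single-valued on $U$, and holomorphic in $t$ near $0$. Put $M=S_0=C_0Y_1$. Then $M\ne0$ and $dM=M\omega$. We show that $M$ is the Jacobian matrix of the required map.

\emph{Step 1: $M$ is polynomial, and the row vector $h\circ M$ is divisible by $h^{m_H}$.} Restrict to a small disc that is transverse to $H$ and meets no other hyperplane, with coordinate $s=h$. Write $R=m_HP_H$. If $tm_H\notin\Z\smallsetminus\{0\}$, then the singularity at $s=0$ is non-resonant. So $Y_t$ is a constant matrix times $s^{tR}\Phi_t(s)$, where $\Phi_t$ is holomorphic on the disc and $\Phi_t(0)=\Id$. Near $t=0$, the matrix $\Phi_t$ is holomorphic in $t$, and $\Phi_0=\Id$.

For small $t\ne0$ this applies to both $t$ and $t+1$. Hence
$$\Phi_tS_t=s^{-tR}\,T\,s^{(t+1)R}\,\Phi_{t+1}$$
for a matrix $T$ independent of $s$. The left side is single-valued and $m_H$ is an integer. So $T$ commutes with $e^{2\pi itR}$, and therefore with $R$. Thus $s^{-R}\Phi_tS_t=T\Phi_{t+1}$ is holomorphic at $s=0$. The Laurent coefficients of $s^{-R}\Phi_tS_t$ are continuous in $t$. Letting $t\to0$, we find that
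$$s^{-R}M=(\Id-P_H)M+s^{-m_H}P_HM$$
is holomorphic at $s=0$.

It follows that $M$ extends holomorphically to $V$, and that $h^{m_H}$ divides $h\circ M$. Contracting $dM=M\omega$ with the Euler field shows that $M$ is homogeneous of degree $c$. So $c$ is a positive integer and $M$ is polynomial.

\emph{Step 2: $M$ is invertible on $U$.} Suppose that $C_0$ has rank $k<r$, and let $X\ne0$ be its image. Choose linear forms $\xi_1,\dots,\xi_k$ that restrict to a basis of $X^*$. The exterior product of the rows $\xi_i\circ M$ is nonzero, has degree $kc$, and is independent of the choice up to a scalar. If $H\not\supseteq X$, we may take $\xi_1=h$, so $h^{m_H}$ divides this product. Hence $\abs m-m_X\le kc$, that is, $m_X\ge(r-k)c$. This contradicts the stability given by Proposition \ref{prop:criterion}. So $C_0$ is invertible. Since $d\log\det M=\tr\omega$, the determinant of $M$ is a nonzero constant times $\prod h^{m_H}$.

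\emph{Step 3: the map.} Write $P_H=v_H\otimes h$. For $\xi,\eta\in V$, we have
$$(\partial_\xi M)\eta=\sum_Hm_H\frac{h(\xi)h(\eta)}{h}Mv_H,$$
which is symmetric in $\xi$ and $\eta$. So $M=DF$, where $F(x)=M(x)x/d$ and $d=c+1$. By Step 1, $F(H)\subseteq H$ for every $H$.

\emph{Step 4: $F^{-1}(0)=0$.} Let $x\ne0$, and put $R=\sum_{H\ni x}m_HP_H$. This operator is self-adjoint and kills $x$, so $x$ is not in its image. On a general line $x+s\xi$, we have
$$s\,\frac{dM}{ds}=M\big(R+O(s)\big).$$
Setting $s=0$ gives $M(x)R=0$. Filter the forms $\lambda\in V^*$ by the order of vanishing of $\lambda\circ M$ at $s=0$. By Step 2, this order is finite when $\lambda\ne0$. If it equals $j$, then the leading coefficient is a left eigenvector of $R$ with eigenvalue $j$. So the forms of positive order make up a space of dimension at most $\rank R$. That is, $\dim\ker M(x)\le\rank R$. Hence $\ker M(x)$ is the image of $R$, and $F(x)\ne0$. Thus $F$ defines an endomorphism $f$ with the stated critical divisor.

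\emph{Step 5: $f$ is not a skew product.} The critical divisor of $F^k$ is $\sum_H\sum_{j<k}m_H(F^j)^*H$. So the part of it that $F^k$ maps to $H$ has degree $m_H(d^k-1)/c$. Suppose that $F^k$ descends to a self-map $G$ of $V/X$, with $0\ne X\ne V$. Then $\det DG$ divides $\det DF^k$, and has degree $(d^k-1)\codim X$. Each component of its zero set is mapped by $F^k$ to a hyperplane of $\cA$ that does not surject onto $V/X$, and so contains $X$. Therefore $m_X\ge c\codim X$, which contradicts stability.
\end{proof}

\section{Classification of critically periodic endomorphisms}\label{sec:Proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Proposition \ref{prop:criterion} shows that (\ref{it:Dunkl}) and (\ref{it:RH}) are equivalent. Proposition \ref{prop:exist} shows that (\ref{it:Dunkl}) implies (\ref{it:fixed}), and (\ref{it:fixed}) clearly implies (\ref{it:periodic}). It remains to deduce (\ref{it:RH}) from (\ref{it:periodic}).

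Let $f$ be as in (\ref{it:periodic}). Then $D\supseteq\Crit(f)$, and $f$ permutes the components of $D$. By Theorem \ref{thm:Linear}, $D$ is an arrangement $\cA$. By Proposition \ref{prop:linear}, the multiplicities $m$ satisfy (\ref{eq:RH}).

Let $e$ be the order of the permutation of $\cA$. For a flat $X$, put $X'=\bigcap_{H\supseteq X}F(H)$. Then $F(X)\subseteq X'$, so $\dim X\le\dim X'$. Also $F(\cA_X)\subseteq\cA_{X'}$. Repeating this operation $e$ times produces a flat contained in $X$. So all these inclusions are equalities. Thus $F$ permutes the flats, preserving dimensions and incidences, and it permutes the equations (\ref{eq:RH}). The weights
$$a_H=\sum_{j=0}^{e-1}m_{F^j(H)}$$
therefore satisfy (\ref{eq:RH}). They are positive, because every cycle in $\cA$ contains a critical hyperplane, and $\abs a=erc$.

Let $X$ be a flat of codimension $k$, with $0<k<r$. By Lemma \ref{lem:bound}, $a_X=\sum_jm_{F^j(X)}\le ekc$. If equality held, then $F$ would descend to $V/F^j(X)\to V/F^{j+1}(X)$ for every $j$, and $F^e$ would descend to $V/X$. As $f$ is not a skew product, the inequality is strict. So $a$ is stable.
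\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Rigid}]
By Theorem \ref{thm:Main}, $\cA=\PC(f)$ is an irreducible Dunkl arrangement. Let $f'$ be an endomorphism with the same critical divisor that induces the same permutation of $\cA$. By Proposition \ref{prop:linear} and Lemma \ref{lem:unique}, $DF$ and $DF'$ satisfy the same equation (\ref{eq:ODE}). So $DF'(DF)^{-1}$ is a constant matrix $T$, and $F'=T\circ F$. The map $T$ preserves every hyperplane of $\cA$, so it is a scalar. Hence $f'=f$.

By Lemma \ref{lem:isolated}, we may choose coordinates in which every hyperplane of $\cA$ is defined over a totally real or CM number field $K$. By the uniqueness just proved, $f$ is fixed by $\Aut(\C/K)$. So it is defined over $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Koch}]
Apply Proposition \ref{prop:linear} to $D=\cB$. Let $m_{ij}$ be the multiplicity of $\{x_i=x_j\}$, and put $s_i=\sum_{j\ne i}m_{ij}$. The flats of codimension two in $\{x_i=x_j\}$ are the $n$ flats $x_i=x_j=x_k$, each on three hyperplanes, and the flats $\{x_i=x_j,\ x_k=x_l\}$, each on two. So (\ref{eq:RH}) reads
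$$\tfrac12\big(n\,m_{ij}+s_i+s_j-2m_{ij}\big)+\big(\abs m-s_i-s_j+m_{ij}\big)=\abs m-c.$$
This says that $m_{ij}=\mu_i+\mu_j$, where $\mu_i=(s_i-c)/n$. Summing gives $\sum\mu_i=c$. By the parity statement in Proposition \ref{prop:linear}, $\mu_i+\mu_j+\mu_k$ is an integer for distinct $i,j,k$, so each $\mu_k$ is an integer. Let $X_i\subset V$ be the line on which all coordinates other than $x_i$ agree. Its image under $F$ is a line, so Lemma \ref{lem:bound} gives $\abs m-s_i\le nc$. Thus $\mu_i\ge0$.

Let $p_x$ be a primitive of $\prod_j(z-x_j)^{\mu_j}$, and define $F_\mu(x)=(p_x(x_i))_i$. This is a well-defined homogeneous self-map of $V$ of degree $d$. If $F_\mu(x)=0$, then $p_x$ has a single finite critical value. So $p_x$ is $(z-z_0)^d/d$ plus a constant, and all $x_i$ equal $z_0$. Hence $F_\mu^{-1}(0)=0$. The difference $p_x(x_i)-p_x(x_j)$ is divisible by $(x_i-x_j)^{m_{ij}+1}$. So $F_\mu$ maps each hyperplane of $\cB$ to itself, and its Jacobian is divisible by $\prod(x_i-x_j)^{m_{ij}}$. By degree, $F_\mu$ and $F$ have the same critical divisor.

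As in the previous proof, $F=T\circ F_\mu$ for some $T\in\GL(V)$. Then $T$ preserves $\cB$. It permutes the lines $X_i$, since these are the lines that lie on the largest number of hyperplanes. They form a projective frame, so $T$ is a scalar times a permutation $\sigma$ of the coordinates. This gives the formula.

Finally, let $x$ be general and put $y_{\sigma(i)}=p_x(x_i)$. Follow $p_x$ by an orientation-preserving homeomorphism of the plane that sends each $y_j$ to $x_j$. The result is a topological polynomial $\phi$ that permutes the marked points by $\sigma$, with local degrees $\mu_i+1$. The map $f$ sends the source configuration of $p_x$ to its target configuration, which is the definition of $R_\phi$.
\end{proof}

\begin{rem}
Some hypothesis on tangencies is needed in Theorem \ref{thm:Linear}. The map
$$[x:y:z]\mapsto[x^3:y^3:\tfrac12(3xyz-z^3)]$$
is critically fixed, and its critical locus consists of the conic $z^2=xy$ and two of its tangent lines. This map is a skew product. We do not know whether the post-critical locus of a critically periodic endomorphism that is not a skew product is always ordinary. If it is, then Theorems \ref{thm:Main} and \ref{thm:Rigid} cover all such endomorphisms.
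\end{rem}

\end{document}
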